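\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[The optimal exponent for the stress field]{The optimal Sobolev exponent of the stress field for quasiuniformly convex integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

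\begin{abstract}
Let $F$ be a quasiuniformly convex integrand with ellipticity ratio at most $K$. We prove that, in every dimension, the stress field $DF(Du)$ of a solution of $\Div(DF(Du))=f$ belongs to $W^{1,m}_\loc$ whenever $f\in L^m_\loc$ and $1<m<2K/(K-1)$. An example shows that this range is optimal for every $K$ and in every dimension. Weak type estimates hold at both of its ends.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the first derivatives of the stress field $V=DF(Du)$ of a solution of
\begin{equation}\label{eq}
\Div(DF(Du))=f\qquad\text{in }\Omega,
\end{equation}
which is the Euler--Lagrange equation of
\[
J(w,\Omega)=\int_\Omega F(Dw)+f\,w\,dx .
\]
Here $\Omega\subseteq\R^N$ is open, $N\ge2$, and $F\in C^1(\R^N)$ is convex. Since $f$ is the trace of $DV$, the most one can hope for is
\begin{equation}\label{conj}
f\in L^m_\loc(\Omega)\quad\Longleftrightarrow\quad V\in W^{1,m}_\loc(\Omega),
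\end{equation}
and only the implication from left to right is in question. We determine all the exponents $m$ for which it follows from a bound on the ellipticity ratio of $F$.

For the Laplacian, \eqref{conj} is the Calder\'on--Zygmund theorem and holds for $1<m<\infty$. For the $p$-Laplacian, and more generally under an Uhlenbeck structure, the case $m=2$ is due to Cianchi and Maz'ya \cite{CM}; see \cite{ACCFM} for global anisotropic versions and \cite{AKM} for fractional estimates with measure data. Some upper bound on $m$ is needed, because the stress field of a planar $p$-harmonic function with $p<2$ may have H\"older exponent strictly less than one \cite{BDW}.

Guarnotta and Mosconi \cite{GM} replaced the Uhlenbeck structure by the following condition, which goes back to Kovalev and Maldonado \cite{KM}.

\begin{definition}
A convex, non-affine $F\in C^1(\R^N)\cap W^{2,1}_\loc(\R^N)$ is \emph{$K$-quasiuniformly convex} ($K$-q.u.c.) if
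\[
\lambda_{\max}(D^2F(z))\le K\,\lambda_{\min}(D^2F(z))\qquad\text{for a.e. }z\in\R^N .
\]
\end{definition}

Their main theorem \cite[Theorem 3.3]{GM} is \eqref{conj} with $m=2$, for local minimizers of $J$ with $f\in W^{-1,p'}(\Omega)$, $p=1+1/K$. They also obtained the perturbative cases $|m-2|\le\delta_0(K,N)$ and $K\le K_0(N,m)$ \cite[Theorem 4.3]{GM}. In the same class, Marino and Mosconi \cite{MM} proved that solutions are locally Lipschitz when $f=0$.

Recently De Filippis, Kuusi and Mingione \cite{DKM} proved \eqref{conj} for $1<m<2+\sigma_0$, together with a weak $(1,1)$ estimate, for operators of $p$-Laplacian type. The number $\sigma_0>0$ comes from Gehring's lemma and depends on $N$, $p$ and the structure constant. Their operators need not be variational, but they have standard $p$-growth and may degenerate only at the origin. A q.u.c.\ integrand, instead, need not be comparable to any power and may degenerate on a dense set.

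\subsection{Main results}
Throughout the paper $K>1$ and
\[
m_K=\frac{2K}{K-1}.
\]
Given a Radon measure $f$, a \emph{weak solution} of \eqref{eq} is a function $u\in W^{1,1}_\loc(\Omega)$ with $F(Du)\in L^1_\loc(\Omega)$ which satisfies \eqref{eq} in the sense of distributions. Local minimizers of $J$ are weak solutions, see Section \ref{quc}.

\begin{theorem}[Theorem \ref{full}]\label{main}
Let $N\ge2$, let $F$ be $K$-q.u.c.\ and let $1<m<m_K$. If $u$ is a weak solution of \eqref{eq} with $f\in L^m_\loc(\Omega)$, then $V=DF(Du)\in W^{1,m}_\loc(\Omega)$ and
\begin{equation}\label{est}
\|DV\|_{L^m(B_R)}\le C\Big(\|f\|_{L^m(B_{2R})}+R^{\frac Nm-N-1}\|V\|_{L^1(B_{2R})}\Big)
\end{equation}
for all $B_{2R}\Subset\Omega$, with $C=C(N,K,m)$.
\end{theorem}

The statement fails for $m=1$, already for the Laplacian. It also fails at the other end, even for continuous $f$ and smooth $u$.

\begin{theorem}[Section \ref{example}]\label{sharp}
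For all $N\ge2$ and $K>1$ there are a $K$-q.u.c.\ integrand $F$ and a bounded continuous $f$ such that $u(x)=x_1x_2$ is a weak solution of \eqref{eq} in $\R^N$ and $DF(Du)\notin W^{1,m_K}_\loc(\R^N)$.
\end{theorem}

Thus \eqref{conj} holds for all $K$-q.u.c.\ integrands if and only if $1<m<m_K$. At the two excluded endpoints we have the following substitutes.

\begin{theorem}[Theorem \ref{full}]\label{ends}
Let $F$ be $K$-q.u.c., let $u$ be a weak solution of \eqref{eq} and let $V=DF(Du)$.
\begin{enumerate}
\item[(i)] If $f$ is a Radon measure, then $V$ is approximately differentiable a.e.\ and its approximate gradient belongs to $L^{1,\infty}_\loc(\Omega)$.
\item[(ii)] If $f\in L^{m_K,1}_\loc(\Omega)$, then $DV\in L^{m_K,\infty}_\loc(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Some comments on the scope of these statements follow.
\begin{itemize}
\item \emph{The range.} It does not depend on $N$. It is optimal for the class of $K$-q.u.c.\ integrands, while a particular $F$ may allow larger exponents.
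\item \emph{The integrand.} No growth condition is imposed. On the other hand, we use the symmetry of $D^2F$, so the non-variational operators of \cite{DKM} are not covered.
\item \emph{The datum.} We do not assume $f\in W^{-1,p'}$, and the energy of $u$ does not appear in \eqref{est}. By lower semicontinuity, Theorem \ref{main} therefore extends to approximable solutions, that is, to the case where $V$ is the $L^1_\loc$ limit of stress fields of weak solutions whose data converge to $f$ in $L^m_\loc$.
\end{itemize}
\end{remark}

\subsection{Outline of the proofs}
As in \cite{GM}, we start from the identity $DV=D^2F(Du)\,D^2u$. It bounds the antisymmetric part of $DV$ by $\frac{K-1}{K+1}$ times the symmetric part. For $m\ge2$ we then need a div-curl inequality with the best constant. When $N=2$ one could use the theory of Beltrami operators \cite{AIS}. In general dimension we prove an inequality for the function $L$ of Burkholder \cite{Bu} and \v Sver\'ak \cite{Sv}, in Proposition \ref{key}.

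The proof of that inequality rests on an obstacle problem which imitates a stopping time. Obstacle problems with a constant threshold were used by Ouyang, Spector and Stockdale \cite{OSS} to obtain dimension-free weak type bounds; see also \cite{BS}. Our threshold is a function, selected by a fixed point argument of Opial's type \cite{Op}. In the plane, Proposition \ref{key} implies Iwaniec's conjecture on the Beurling--Ahlfors transform (see \cite{BMS} for this implication). That conjecture was recently proved in \cite{Ag}, after the work of Guerra \cite{Gu} on symmetric matrices. We need the inequality for matrix fields in $\R^N$, so we give a complete proof. It does not rely on \cite{Ag}, but we have not compared the two arguments, and we claim no priority for the inequality itself.

For $m<2$ we compare $u$ with the minimizer of a functional penalized by the $L^1$ distance from $u$. This device and the resulting level set estimate are those of \cite{DKM}. We add a weight that blows up at the boundary, which removes the need for comparison estimates based on $p$-growth.

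The example of Theorem \ref{sharp} uses a staircase laminate, in the manner of Faraco \cite{Fa} and Astala, Faraco and Sz\'ekelyhidi \cite{AFS}. Here the laminate is built into the integrand, while the solution stays fixed.

\subsection{Structure of the paper}
Section \ref{prel} contains the div-curl inequality and the facts on q.u.c.\ functions that we use. In Section \ref{proofs} we prove the estimates for smooth solutions, extend them to weak solutions, and construct the example. Section \ref{appl} gives two consequences.

\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item[-] Vectors and matrices carry the Euclidean scalar product $(\cdot,\cdot)$ and norm $|\cdot|$. We write $(DW)_{ij}=\partial_jW^i$, and the divergence of a matrix field is taken row by row. We set $\hat v=v/|v|$ for $v\ne0$ and $\hat 0=0$.
\item[-] $\|\cdot\|_m$ and $\|\cdot\|_{m,q}$ are the Lebesgue and Lorentz (quasi)norms. Balls appearing in the same formula are concentric.
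\item[-] We put $k=(K-1)/(K+1)$. The conjugate of $F$ is $F^*(\xi)=\sup_z\{(\xi,z)-F(z)\}$.
\end{itemize}

\section{Preliminaries}\label{prel}

\subsection{Functional inequalities}
For vectors $z,w$, possibly of different dimensions, let
\[
L(z,w)=\begin{cases}|z|^2-|w|^2&\text{if }|z|+|w|\le1,\\ 2|z|-1&\text{otherwise.}\end{cases}
\]
The function $L$ is continuous, and $L(z,w)\ge2|z|-1$ everywhere.

We use two standard facts about a vector valued $v\in W^{2,2}_\loc$. First, $Dv$ and $D^2v$ vanish a.e.\ on $\{v=0\}$. Second, Kato's inequality
\begin{equation}\label{kato}
(\hat v,\Delta v)\le\Delta|v|
\end{equation}
holds in the sense of distributions. It follows by letting $\eps\to0$ in $\Delta v_\eps\ge(v,\Delta v)/v_\eps$, where $v_\eps=(|v|^2+\eps^2)^{1/2}$.

\begin{proposition}\label{key}
Let $\T=\R^N/\ell\mathbb Z^N$, and let $\D=\sum_{ij}A_{ij}\partial_i\partial_j$, where the $A_{ij}:\R^{n_1}\to\R^{n_2}$ are constant linear maps such that $|\sum_{ij}\xi_i\xi_jA_{ij}v|\le|\xi|^2|v|$ for all $\xi$ and $v$. Then
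\[
\int_\T L(\Delta\phi,\D\phi)\,dx\ge0\qquad\text{for all }\phi\in C^\infty(\T;\R^{n_1}).
\]
\end{proposition}

\begin{proof}
Fix $\mu>0$ and set $\Delta_\mu=\Delta-\mu$, $\bar z=\Delta_\mu\phi$, $\bar w=\D\phi$. It suffices to show that $\int_\T L(\bar z,\bar w)\,dx\ge0$ and then let $\mu\to0$. In this proof $\|\cdot\|$ is the norm of $L^2(\T)$. Plancherel's theorem gives
\begin{equation}\label{plan}
\|\D\psi\|\le\|\Delta_\mu\psi\|\qquad\text{for all }\psi\in W^{2,2}(\T;\R^{n_1}).
\end{equation}

\emph{Step 1} (An obstacle problem with variable threshold).
Let $\mathcal A=\{a\in L^2(\T):0\le a\le1\}$. For $a\in\mathcal A$, let $y_a$ be the unique minimizer in $W^{1,2}(\T;\R^{n_1})$ of
\[
\int_\T\frac12|Dy|^2+\frac\mu2|y|^2+a\,|y|-(\bar z,y)\,dx ,
\]
and set
\[
z_a=\Delta_\mu(\phi+y_a),\qquad w_a=\D(\phi+y_a).
\]
Minimality gives $\langle z_a,\psi\rangle\le\int a|\psi|\,dx$ for all $\psi\in W^{1,2}$. Comparison with $(1\pm\eps)y_a$ gives equality for $\psi=y_a$. Hence $z_a$ is a function and
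\begin{equation}\label{obst}
|z_a|\le a\ \text{ a.e.},\qquad z_a=a\,\hat y_a\ \text{ a.e. on }\{y_a\ne0\}.
\end{equation}
Since $\Delta_\mu y_a=z_a-\bar z$, the functions $y_a$ are bounded in $W^{2,2}$, uniformly in $a$. In particular
\begin{equation}\label{coinc}
(z_a,w_a)=(\bar z,\bar w)\qquad\text{a.e. on }\{y_a=0\}.
\end{equation}

\emph{Step 2} (Dependence on the threshold).
We claim that, if $a_n\rightharpoonup a$ weakly in $L^2$ with $a_n\in\mathcal A$, then
\begin{equation}\label{nonexp}
\|z_{a_n}-z_a\|\le\|a_n-a\|+o(1).
\end{equation}
Write $y_n,z_n,y,z$ for $y_{a_n},z_{a_n},y_a,z_a$. If a subsequence of $(y_n)$ converges weakly in $W^{2,2}$, it converges strongly in $W^{1,2}$. We can then pass to the limit in the minimality inequality and find that the limit is $y$. Therefore $v_n=y_n-y$ tends to zero weakly in $W^{2,2}$ and strongly in $W^{1,2}$. The functions
\[
r_n=z_n-z=\Delta_\mu v_n
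\]
satisfy $|r_n|\le2$ and $r_n\rightharpoonup0$ in $L^2$.

On $\{y\ne0\}$ we have $\hat y_n\to\hat y$ in measure. By \eqref{obst}, the bounded sequence $r_n-(a_n-a)\hat y$ tends to zero in measure on this set. Thus
\begin{equation}\label{part1}
\int_{\{y\ne0\}}|r_n|^2\,dx\le\int_{\{y\ne0\}}|a_n-a|\,|r_n|\,dx+o(1).
\end{equation}

On $\{y=0\}$ we have $v_n=y_n$. Moreover $r_n=0$ a.e.\ where $v_n=0$. So \eqref{obst} gives $(z_n,r_n)=a_n(\hat v_n,r_n)$ a.e.\ on $\{y=0\}$, that is,
\begin{equation}\label{part2}
|r_n|^2=(a_n-a)(\hat v_n,r_n)+a\,(\hat v_n,r_n)-(z,r_n)\qquad\text{a.e. on }\{y=0\}.
\end{equation}
The integral of the last term over $\{y=0\}$ tends to zero by weak convergence. By \eqref{kato}, for every smooth $\psi\ge0$,
\[
\limsup_n\int_\T\psi\,(\hat v_n,r_n)\,dx\le\lim_n\int_\T|v_n|\,\Delta\psi\,dx=0 .
\]
Since $|(\hat v_n,r_n)|\le2$, the left-hand side is nonpositive for every nonnegative $\psi\in L^1$, by density. We take $\psi=a\,\mathbf 1_{\{y=0\}}$, integrate \eqref{part2} and add \eqref{part1}. The result is
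\[
\|r_n\|^2\le\|a_n-a\|\,\|r_n\|+o(1),
\]
which implies \eqref{nonexp}.

\emph{Step 3} (Choice of the threshold).
Define $\Phi:\mathcal A\to\mathcal A$ by $\Phi(a)=(1-|w_a|)_+$. By \eqref{plan} and \eqref{nonexp},
\begin{equation}\label{Phi}
\|\Phi(a_n)-\Phi(a)\|\le\|a_n-a\|+o(1)\qquad\text{whenever }a_n\rightharpoonup a .
\end{equation}
In particular $\Phi$ is continuous in $L^2$. Let $\Pi_n$ be the operator of averaging over the cubes of the $n$-th dyadic partition of $\T$. The set $\Pi_n\mathcal A\subseteq\mathcal A$ is convex, compact and finite dimensional, so Brouwer's theorem provides $a_n=\Pi_n\Phi(a_n)$. Along a subsequence, $a_n\rightharpoonup a\in\mathcal A$. By \eqref{Phi},
\[
\|a_n-\Phi(a)\|\le\|\Phi(a_n)-\Phi(a)\|+\|\Pi_n\Phi(a)-\Phi(a)\|\le\|a_n-a\|+o(1).
\]
On the other hand, weak convergence gives
\[
\|a_n-\Phi(a)\|^2=\|a_n-a\|^2+\|a-\Phi(a)\|^2+o(1).
\]
Hence $a=\Phi(a)$.

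\emph{Step 4} (Conclusion).
Let $y,z,w$ correspond to this fixed point, so that $a=(1-|w|)_+$. We show that
\begin{equation}\label{point}
|z|^2-|w|^2\le L(\bar z,\bar w)+2(\hat y,\Delta y)\qquad\text{a.e. in }\T.
\end{equation}
On $\{y=0\}$ we have $(z,w)=(\bar z,\bar w)$ by \eqref{coinc}, and $|z|\le(1-|w|)_+$. Either $|z|+|w|\le1$, and then \eqref{point} is an equality, or $z=0$ and $|w|>1$, and then it reads $-|w|^2\le-1$.

On $\{y\ne0\}$ we have $|z|=(1-|w|)_+$. Hence $|w|\ge1-|z|\ge0$, so that $|z|^2-|w|^2\le2|z|-1$. Furthermore
\[
|z|=(\hat y,z)=(\hat y,\bar z)+(\hat y,\Delta y)-\mu|y|\le|\bar z|+(\hat y,\Delta y),
\]
and \eqref{point} follows from $2|\bar z|-1\le L(\bar z,\bar w)$.

We now integrate \eqref{point}. The left-hand side has nonnegative integral by \eqref{plan}, and $(\hat y,\Delta y)$ has nonpositive integral by \eqref{kato}. This completes the proof.
\end{proof}

\begin{corollary}\label{level}
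For $W\in C_c^\infty(\R^N;\R^N)$ set
\[
Z=DW+DW^t-(\Div W)I,\qquad Y=DW-DW^t+(\Div W)I,\qquad\sigma=|Z|+|Y| .
\]
Then, for all $t>0$,
\[
\int_{\R^N}(\sigma-t)_+\,(|Z|-|Y|-t)\,dx\le0 .
\]
\end{corollary}

\begin{proof}
We regard $W$ as a field on a large torus. On matrix fields consider $\D\phi=2D\Div\phi-\Delta\phi$. Its symbol is $|\xi|^2$ times a reflection, so Proposition \ref{key} applies and $\|\D\phi\|_2=\|\Delta\phi\|_2$.

As $Z$ has zero mean, we can solve $\Delta\phi=Z$. Then $\Delta\Div\phi=\Div Z=\Delta W$, whence $D\Div\phi=DW$ and $\D\phi=2DW-Z=Y$. Consequently $\int L(Z/t,Y/t)\,dx\ge0$ and $\int|Z|^2-|Y|^2\,dx=0$. The claim follows from the identity
\[
|Z|^2-|Y|^2-t^2L(Z/t,Y/t)=(\sigma-t)_+\,(|Z|-|Y|-t).\qedhere
\]
\end{proof}

\begin{lemma}\label{global}
Suppose that $W\in C_c^\infty(\R^N;\R^N)$ and a measurable $G\ge0$ satisfy
\begin{equation}\label{cone}
|DW-DW^t|\le k\,|DW+DW^t|+G,\qquad|\Div W|\le G .
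\end{equation}
Then
\[
\|DW\|_m\le C(N,K,m)\|G\|_m\quad\text{for }2\le m<m_K,\qquad\|DW\|_{m_K,\infty}\le C(N,K)\|G\|_{m_K,1}.
\]
For $m=2$ it is enough that $W\in W^{1,2}$ has compact support.
\end{lemma}

\begin{proof}
In the notation of Corollary \ref{level}, we have $2|DW|\le\sigma$ and $|Y|\le k|Z|+3\sqrt N\,G$. Therefore
\[
K(|Z|-|Y|)-\sigma=(K+1)(k|Z|-|Y|)\ge-c\,G,\qquad c=6K\sqrt N,
\]
and the corollary yields
\begin{equation}\label{ode}
\int(\sigma-t)_+(\sigma-Kt)\,dx\le c\int(\sigma-t)_+\,G\,dx\qquad\text{for all }t>0 .
\end{equation}
Letting $t\to0$ proves the case $m=2$. This case extends to $W^{1,2}$ by mollification, since a mollified field $W_j$ satisfies \eqref{cone} with $G+C|DW_j-DW|$ in place of $G$.

For $m>2$ we multiply \eqref{ode} by $t^{m-3}$ and integrate over $(0,\infty)$. We obtain
\[
\Big(\frac1{(m-2)(m-1)}-\frac K{(m-1)m}\Big)\int\sigma^m\,dx\le\frac c{(m-2)(m-1)}\int\sigma^{m-1}G\,dx .
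\]
Since $m-K(m-2)=(K-1)(m_K-m)$, H\"older's inequality gives
\[
(K-1)(m_K-m)\,\|\sigma\|_m\le c\,m\,\|G\|_m .
\]

For the endpoint, let $\beta=m_K-2=2/(K-1)$ and $\Psi(t)=\int(\sigma-t)_+^2\,dx$. The left-hand side of \eqref{ode} equals $\Psi+t\Psi'/\beta$, so
\[
(t^\beta\Psi)'\le c\,\beta\,t^{\beta-1}\int(\sigma-t)_+\,G\,dx .
\]
Integrating from $0$ to $t$ and using H\"older's inequality in Lorentz spaces,
\[
t^{m_K}|\{\sigma>2t\}|\le t^\beta\Psi(t)\le c\int\sigma^{m_K-1}G\,dx\le C\|\sigma\|_{m_K,\infty}^{m_K-1}\|G\|_{m_K,1}.
\]
Taking the supremum over $t$ concludes the proof.
\end{proof}

\subsection{Quasiuniform convexity}\label{quc}
Let $F$ be $K$-q.u.c. We recall some known facts, for which we refer to \cite{KM,Ko}, \cite[Proposition 2.3]{GM} and \cite[Section 2]{MM}. The function $F$ is strictly convex and superlinear, and $DF$ is a $K^{N-1}$-quasiconformal homeomorphism of $\R^N$. There are $\delta>0$ and an increasing function $\omega$ with $\omega(0^+)=0$, both depending only on $N$ and $K$, such that
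\begin{gather}
(DF(y)-DF(z),y-z)\ge\delta\,|DF(y)-DF(z)|\,|y-z|,\label{mono}\\
|DF(y)-DF(z)|\le\omega\Big(\frac{|y-z|}{|y'-z|}\Big)\,|DF(y')-DF(z)|\label{qs}
\end{gather}
for all $y,y',z$ with $y'\ne z$. Finally, mollification and Moreau--Yosida regularization preserve $K$-q.u.\ convexity.

Set $F(y|z)=F(y)-F(z)-(DF(z),y-z)$. Then
\begin{equation}\label{breg}
c\,|DF(y)-DF(z)|\,|y-z|\le F(y|z)\le|DF(y)-DF(z)|\,|y-z|
\end{equation}
with $c=c(N,K)>0$. The upper bound follows from convexity. For the lower bound, let $y'=(y+z)/2$. Convexity gives $F(y|z)\ge(DF(y')-DF(z),y'-z)$, and we apply \eqref{mono} and \eqref{qs}.

Taking $z=0$ in \eqref{qs} and \eqref{breg}, and recalling that $F^*(DF(y))=(DF(y),y)-F(y)$, we get
\begin{equation}\label{growth}
|F(-y)|+|F^*(DF(y))|+\sup_{|h|\le1}|DF(y+h)|\le C_F\,\big(1+|y|+|F(y)|\big).
\end{equation}
Thus, if $u\in W^{1,1}_\loc$ and $F(Du)\in L^1_\loc$, the functions $V$, $F(-Du)$ and $F^*(V)$ are locally integrable. Estimate \eqref{growth} also allows us to differentiate $J$ along smooth variations, so local minimizers are weak solutions.

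We call a $K$-q.u.c.\ integrand \emph{regular} if it is smooth and $\eps I\le D^2F\le\eps^{-1}I$ for some $\eps>0$.

\begin{lemma}\label{reg}
For every $K$-q.u.c.\ $F$ there are regular $K$-q.u.c.\ integrands $H_j$ such that $H_j\to F$, $DH_j\to DF$ and $H_j^*\to F^*$ locally uniformly.
\end{lemma}

\begin{proof}
Take the Moreau--Yosida regularization of $F$ with parameter $1/j$, whose gradient is $j$-Lipschitz. Mollify it at a sufficiently small scale and add $|z|^2/j$. The resulting $H_j$ are regular and converge to $F$ pointwise. By convexity, $H_j\to F$ and $DH_j\to DF$ locally uniformly.

Given $M$, choose $r$ such that $F-F(0)>(M+1)r$ on $\{|z|=r\}$. For large $j$, convexity gives $H_j(z)-H_j(0)\ge M|z|$ for $|z|\ge r$, and the same holds for $F$. When $|\xi|\le M$, the suprema defining $H_j^*(\xi)$ and $F^*(\xi)$ can thus be restricted to $|z|\le r$. The convergence of the conjugates follows.
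\end{proof}

\section{Regularity of the stress field}\label{proofs}

\subsection{The smooth setting}
In this subsection $F$ is a regular $K$-q.u.c.\ integrand, the balls are centered at the origin, and
\[
u\in C^\infty(\overline{B_2}),\qquad V=DF(Du),\qquad f=\Div V .
\]
All constants depend only on $N$, $K$ and, where it appears, $m$. The first lemma is a variant of \cite[Lemma 3.1]{GM}.

\begin{lemma}\label{matrix}
Let $v\in W^{2,2}_\loc(B_2)$ and $U=DF(Dv)$, and let $\eta\ge0$ be Lipschitz with compact support in $B_2$. Then $W=\eta U$ satisfies \eqref{cone} a.e., with
\[
G=\eta\,|\Div U|+4\,|U|\,|D\eta| .
\]
\end{lemma}

\begin{proof}
We have $DU=PS$ with $P=D^2F(Dv)$ and $S=D^2v$. In an orthonormal basis of eigenvectors of $P$, with eigenvalues $\lambda_i$, the entries of $DU\pm DU^t$ are $(\lambda_i\pm\lambda_j)S_{ij}$. Since $|\lambda_i-\lambda_j|\le k(\lambda_i+\lambda_j)$, we get $|DU-DU^t|\le k|DU+DU^t|$. It remains to use $DW=\eta\,DU+U\otimes D\eta$.
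\end{proof}

\begin{proposition}\label{super}
For $2\le m<m_K$,
\begin{equation}\label{apriori}
\|DV\|_{L^m(B_1)}\le C\big(\|f\|_{L^m(B_2)}+\|V\|_{L^1(B_2)}\big).
\end{equation}
Moreover,
\begin{equation}\label{aprioriend}
\|DV\|_{L^{m_K,\infty}(B_1)}\le C\big(\|f\|_{L^{m_K,1}(B_2)}+\|V\|_{L^1(B_2)}\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta\in C_c^\infty(B_2;[0,1])$ equal $1$ on $B_1$, and set $W=\zeta^bV$ for an integer $b\ge2$. All norms are taken on $B_2$. Lemmas \ref{global} and \ref{matrix} give
\[
\|DW\|_m\le C\big(\|f\|_m+\|\zeta^{b-1}V\|_m\big).
\]
Let $s=mN/(N-1)$, so that $\|W\|_s\le C\|DW\|_m$ by Sobolev's inequality. Define $r$ by $1/r=(1-1/b)/s+1/b$. As $r\to s$ when $b\to\infty$, we can fix $b$ so that $r>m$. By H\"older's inequality,
\[
\|\zeta^{b-1}V\|_r\le\|W\|_s^{1-1/b}\|V\|_1^{1/b}\le C\|DW\|_m^{1-1/b}\|V\|_1^{1/b}.
\]
Young's inequality now yields
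\[
\|DW\|_m+\|\zeta^{b-1}V\|_r\le C(\|f\|_m+\|V\|_1),
\]
which contains \eqref{apriori}.

For \eqref{aprioriend}, choose $m<m_K$ and $b$ so that $r>m_K$. The last estimate then bounds $\zeta^{b-1}V$ in $L^{m_K,1}$, and the endpoint case of Lemma \ref{global} applies.
\end{proof}

\begin{lemma}\label{trunc}
Let $\Lambda=\|f\|_{L^1(B_2)}+\|V\|_{L^1(B_2)}$. There is $C_0=C_0(N,K)$ such that for every $t>C_0\Lambda$ one can find $V_t\in W^{1,2}(B_1;\R^N)$ with
\begin{equation}\label{lusin}
t^2\,|\{x\in B_1:V_t\ne V\}|+\|V_t\|^2_{W^{1,2}(B_1)}\le C\Big(\int_{B_2}|f|\min\{|f|,t\}\,dx+\Lambda^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\Lambda>0$. All integrals are taken on $B_2$. Put
\[
d(x)=1-|x|/2,\qquad q=2N,\qquad\rho=d^{-q}\ge1,\qquad\eta=d^{q+1}\le1/\rho .
\]

\emph{Step 1} (The penalized problem).
Let $v$ minimize
\[
\int F(Dv)+t\rho\,|v-u|\,dx\qquad\text{in }u+W^{1,2}_0(B_2).
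\]
Set $V_t=DF(Dv)\in L^2(B_2)$, $h=\Div V_t$ and $E=\{v\ne u\}$. Smooth variations show that $|h|\le t\rho$. Since $F$ is regular, it follows that $v\in W^{2,2}_\loc(B_2)$. Hence $V_t=V$ and $h=f$ a.e.\ outside $E$.

Let $\psi=\max\{-\eps,\min\{v-u,\eps\}\}$. We compare $v$ with $v-\psi$, noting that $|v-u-\psi|=|v-u|-|\psi|$. By convexity,
\[
t\int\rho\,|\psi|\,dx\le\int_{\{|v-u|<\eps\}}F(Du)-F(Dv)\,dx\le-\int(V,D\psi)\,dx=\int f\psi\,dx .
\]
Dividing by $\eps$ and letting $\eps\to0$ gives
\begin{equation}\label{bad}
t\int_E\rho\,dx\le\int_E|f|\,dx .
\end{equation}
The right-hand side is at most $\frac t2\int_E\rho\,dx+\int_{\{|f|>t/2\}}|f|\,dx$. Therefore
\begin{equation}\label{bad2}
t^2|E|\le t^2\int_E\rho\,dx\le4\int|f|\min\{|f|,t\}\,dx .
\end{equation}
On $E$ we have $\eta^2h^2\le t^2$. Outside $E$ we have $h=f$ and $\eta|f|\le t$, so that $\eta^2h^2\le|f|\min\{|f|,t\}$. Together with \eqref{bad2}, this gives
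\begin{equation}\label{hh}
\int\eta^2h^2\,dx\le5\int|f|\min\{|f|,t\}\,dx .
\end{equation}

\emph{Step 2} (The quadratic estimate).
Apply Lemmas \ref{global} and \ref{matrix}, with $m=2$, to $(d-\eps)_+^{q+1}V_t$, and let $\eps\to0$. Since $|D\eta|\le C/\rho$, we find that $W=\eta V_t\in W^{1,2}_0(B_2)$ and
\begin{equation}\label{quad}
\|DW\|_2\le C\big(\|\eta h\|_2+\|V_t/\rho\|_2\big).
\end{equation}
Let $E'=E\cup\{|V|>C_0\Lambda\rho\}$. By \eqref{bad} and $t>C_0\Lambda$,
\[
\int_{E'}\rho\,dx\le\frac{\|f\|_1}t+\frac{\|V\|_1}{C_0\Lambda}\le\frac1{C_0}.
\]
Outside $E'$ we have $|V_t|/\rho\le C_0\Lambda$. On $E'$ we use $|V_t|/\rho=|W|\rho^{1/q}$. Let $s=2N/(N-1)$, so that $1/s+1/q=1/2$. The inequalities of H\"older and Sobolev give
\[
\|V_t/\rho\|_2\le C\,C_0\Lambda+\|W\|_s\Big(\int_{E'}\rho\,dx\Big)^{1/q}\le C\,C_0\Lambda+C\,C_0^{-1/q}\|DW\|_2 .
\]
For $C_0$ large, the last term is absorbed in \eqref{quad}. Since $d\ge1/2$ on $B_1$, we also have $\|V_t\|_{W^{1,2}(B_1)}\le C\|DW\|_2$. Now \eqref{lusin} follows from \eqref{bad2} and \eqref{hh}.
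\end{proof}

\begin{proposition}\label{sub}
Estimate \eqref{apriori} holds for $1<m<2$ as well.
\end{proposition}

\begin{proof}
We have $DV=DV_t$ a.e.\ on $\{V=V_t\}$. Hence \eqref{lusin} and Chebyshev's inequality give
\[
|\{x\in B_1:|DV|>t\}|\le\frac C{t^2}\Big(\int_{B_2}|f|\min\{|f|,t\}\,dx+\Lambda^2\Big)\qquad\text{for }t>C_0\Lambda .
\]
For smaller $t$ we bound the left-hand side by $|B_1|$. We multiply by $t^{m-1}$ and integrate, using
\[
\int_0^\infty t^{m-3}|f|\min\{|f|,t\}\,dt=\Big(\frac1{m-1}+\frac1{2-m}\Big)|f|^m .
\]
This yields $\|DV\|^m_{L^m(B_1)}\le C(\|f\|^m_{L^m(B_2)}+\Lambda^m)$, and \eqref{apriori} follows.
\end{proof}

\subsection{Weak solutions}
Let $\varphi_n$ be standard mollifiers. The next approximation uses no information on $f$ other than the equation itself.

\begin{lemma}\label{approx}
Let $F$ be $K$-q.u.c., let $u$ be a weak solution of \eqref{eq} with stress field $V$, and let $B\Subset\Omega$ be a ball. There are regular $K$-q.u.c.\ integrands $F_n$ and functions $u_n\in C^\infty(B)$ such that $V_n=DF_n(Du_n)$ satisfies
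\[
\Div V_n=f*\varphi_n\ \text{ in }B,\qquad V_n\to V\ \text{ in }L^1(B).
\]
\end{lemma}

\begin{proof}
\emph{Step 1} (Choice of the integrands).
Set $u^n=u*\varphi_n$, $V^n=V*\varphi_n$ and
\[
g_n=F(Du^n)+F^*(V^n)-(V^n,Du^n).
\]
Then $g_n\to0$ a.e., because $V=DF(Du)$. By the inequalities of Young and Jensen,
\[
0\le g_n\le\varphi_n*\big[F(Du)+F(-Du)+2F^*(V)\big].
\]
The right-hand side converges in $L^1(B)$ by \eqref{growth}, so $\int_Bg_n\,dx\to0$. For fixed $n$, the fields $Du^n$ and $V^n$ are bounded in $B$. By Lemma \ref{reg} we can therefore choose regular $F_n$ such that $\sup_{|z|\le2}|DF_n(z)|\le M$ for some $M$ independent of $n$, and
\begin{equation}\label{gap}
\int_BF_n(Du^n)+F_n^*(V^n)-(V^n,Du^n)\,dx\to0 .
\end{equation}

\emph{Step 2} (The approximating problems).
Let $u_n$ minimize $\int_BF_n(Dw)-(V^n,Dw)\,dx$ in $u^n+W^{1,2}_0(B)$. Then $\Div V_n=\Div V^n=f*\varphi_n$, and $u_n\in C^\infty(B)$ by classical regularity theory.

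Put $z^n=DF_n^{-1}(V^n)$, so that $F_n(y|z^n)=F_n(y)+F_n^*(V^n)-(V^n,y)$. By minimality and \eqref{gap}, $\int_BF_n(Du_n|z^n)\,dx\to0$. Hence, by \eqref{breg},
\begin{equation}\label{prod}
\int_B|V_n-V^n|\,|Du_n-z^n|\,dx\to0 .
\end{equation}

\emph{Step 3} (Convergence of the stress fields).
Fix $\eps>0$. At a point where $|Du_n-z^n|<\eps$, pick $y'$ with $|y'|\le2$ and $|y'-z^n|\ge1$. Then \eqref{qs} gives $|V_n-V^n|\le\omega(\eps)(M+|V^n|)$. So, everywhere in $B$,
\[
|V_n-V^n|\le\eps^{-1}|V_n-V^n|\,|Du_n-z^n|+\omega(\eps)(M+|V^n|).
\]
We integrate, use \eqref{prod}, and let first $n\to\infty$ and then $\eps\to0$. This gives $V_n-V^n\to0$ in $L^1(B)$. Since $V^n\to V$ in $L^1(B)$, the lemma follows.
\end{proof}

\begin{theorem}\label{full}
Let $F$ be $K$-q.u.c., let $u$ be a weak solution of \eqref{eq}, let $V=DF(Du)$ and let $B_{2R}\Subset\Omega$.
\begin{enumerate}
\item[(i)] If $1<m<m_K$ and $f\in L^m_\loc(\Omega)$, then $V\in W^{1,m}(B_R)$ and \eqref{est} holds.
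\item[(ii)] If $f\in L^{m_K,1}_\loc(\Omega)$, then \eqref{est} holds with $m=m_K$, with the $L^{m_K,\infty}$ norm of $DV$ and the $L^{m_K,1}$ norm of $f$.
\item[(iii)] If $f$ is a Radon measure, then $V$ has an approximate gradient $D_{\rm ap}V$ a.e., and
\[
\|D_{\rm ap}V\|_{L^{1,\infty}(B_R)}\le C(N,K)\big(|f|(\overline{B_{2R}})+R^{-1}\|V\|_{L^1(B_{2R})}\big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Translating and replacing $u$ by $u(R\,\cdot)/R$, we may assume that $R=1$. Apply Lemma \ref{approx} on a ball slightly larger than $B_2$.

In case (i), $f*\varphi_n\to f$ in $L^m(B_2)$. Propositions \ref{super} and \ref{sub} bound $DV_n$ in $L^m(B_1)$, and \eqref{est} follows by weak lower semicontinuity. Case (ii) follows in the same way from \eqref{aprioriend}, because $L^{m_K,\infty}$ has the equivalent, weakly lower semicontinuous norm $\sup_E|E|^{1/m_K-1}\int_E|g|\,dx$.

For (iii), let $\Lambda=|f|(\overline{B_2})+\|V\|_{L^1(B_2)}$ and $t>C_0\Lambda$. For large $n$, Lemma \ref{trunc} provides fields $V_{n,t}$. Along a subsequence they converge, weakly in $W^{1,2}(B_1)$ and a.e., to some $V_t$, while $V_n\to V$ a.e. By Fatou's lemma and lower semicontinuity,
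\[
t^2\,|\{x\in B_1:V_t\ne V\}|+\|V_t\|^2_{W^{1,2}(B_1)}\le C\,t\Lambda .
\]
At a.e.\ point of $\{V=V_t\}$, the field $V$ is approximately differentiable and $D_{\rm ap}V=DV_t$. As $t$ is arbitrarily large, $D_{\rm ap}V$ exists a.e.\ in $B_1$. Chebyshev's inequality gives $t\,|\{x\in B_1:|D_{\rm ap}V|>t\}|\le C\Lambda$. For $t\le C_0\Lambda$ this bound is trivial.
\end{proof}

\subsection{An example}\label{example}
We write $z=(z_1,z_2,y)$ with $y\in\R^{N-2}$, and $[a,b,c]={\rm diag}(a,b,c,\dots,c)$. When $N=2$, the variable $y$ and the entry $c$ are to be ignored.

\begin{lemma}\label{split}
Let $\mathcal U$ be an open convex set of symmetric matrices, and let $A,A'\in\mathcal U$. Let $U\subset\R^2$ be bounded and open, and let $H\in C^\infty(\R^N)$ satisfy $D^2H=A$ in a neighbourhood of $U\times\{0\}$. Assume one of the following, with $\alpha>0$:
\begin{enumerate}
\item[(a)] $A=\theta A'+(1-\theta)A''$, where $\theta\in(0,1)$, $A''\in\mathcal U$ and $A'-A''=\alpha\,e_i\otimes e_i$ for some $i\in\{1,2\}$;
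\item[(b)] $A'-A=[0,0,\alpha]$, in which case we set $\theta=1$.
\end{enumerate}
Then for each $\eps\in(0,1)$ there are $\psi\in C_c^\infty(U\times\{|y|<1\})$ and an open $U'\subseteq U$ such that
\begin{gather*}
\|\psi\|_{C^1}+\|\partial_1\partial_2\psi\|_\infty\le\eps,\qquad|U'|\ge(1-\eps)\,\theta\,|U|,\\
D^2(H+\psi)\in\mathcal U\ \text{ on }{\rm supp}\,\psi,\qquad D^2(H+\psi)=A'\ \text{ near }U'\times\{0\}.
\end{gather*}
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ on an open set $U_0$ with $|U_0|\ge(1-\eps/2)|U|$. Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\delta>0$ set
\[
\vartheta_\delta(y)=\vartheta(\log|y|/\log\delta),\qquad\vartheta_\delta(0)=1 .
\]
This function equals $1$ near $0$, vanishes for $|y|\ge\delta$, and satisfies
\[
|y|\,|D\vartheta_\delta|+|y|^2|D^2\vartheta_\delta|\le C/|\log\delta| .
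\]
If $N=2$, put $\vartheta_\delta=1$. For small $\delta$ we have $D^2H=A$ on the support of $\chi\vartheta_\delta$.

In case (a), fix such a $\delta$. Take a smooth $1$-periodic $h$ with $-\theta\alpha\le h''\le(1-\theta)\alpha$ and $h''=(1-\theta)\alpha$ on an open interval $I_0\subset(0,1)$ of length at least $(1-\eps/2)\theta$. One obtains $h''$ by mollifying the mean zero step function with these two values. Set $\psi=\ell^2h(z_i/\ell)\,\chi\,\vartheta_\delta$. As $\ell\to0$,
\[
\|\psi\|_{C^1}=O(\ell),\qquad D^2\psi=\chi\,\vartheta_\delta\,h''(z_i/\ell)\,e_i\otimes e_i+O(\ell).
\]
So $A+D^2\psi$ lies within $O(\ell)$ of the segment joining $A''$ to $A'$, which is a compact subset of $\mathcal U$. The set $U'=U_0\cap\{z_i/\ell\in I_0+\mathbb Z\}$ has measure tending to $|I_0|\,|U_0|$. All the requirements hold for small $\ell$.

In case (b), set $\psi=\frac\alpha2|y|^2\chi\,\vartheta_\delta$ and $U'=U_0$. Then
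\[
\|\psi\|_{C^1}=O(\delta),\qquad D^2\psi=\chi\,\vartheta_\delta\,[0,0,\alpha]+O(1/|\log\delta|),
\]
and we conclude in the same way, taking $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
\emph{Step 1} (The staircase).
Fix an integer $j_0>m_K$, so that $1+1/j_0<K$. For $j\ge j_0$, the set of symmetric matrices
\[
\mathcal U_j=\{M:\ j/K<\lambda_{\min}(M),\ \ \lambda_{\max}(M)<K\lambda_{\min}(M)\}
\]
is open and convex, and $\mathcal U_{j+1}\subseteq\mathcal U_j$. Start from $F_{j_0}=j_0|z|^2/2$ and $U_{j_0}=(0,1)^2$.

Suppose that $F_j$ is smooth and $D^2F_j=jI$ near $U_j\times\{0\}$. For $\kappa\in(1+1/j,K)$ we have
\begin{align*}
[j,j,j]&=\theta_1\,[j+1,j,j]+(1-\theta_1)\,[j/\kappa,j,j],\\
[j+1,j,j]&=\theta_2\,[j+1,j+1,j]+(1-\theta_2)\,[j+1,(j+1)/\kappa,j],
\end{align*}
where
\[
\theta_1=\frac{j}{j+1+\frac1{\kappa-1}},\qquad\theta_2=\frac{j-\frac1{\kappa-1}}{j+1}.
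\]
All these matrices belong to $\mathcal U_j$, and so does $(j+1)I$. As $\kappa\uparrow K$, the product $\theta_1\theta_2$ tends to a positive number
\[
\gamma_j=1-\frac{m_K}j+O(j^{-2}).
\]
We apply Lemma \ref{split} with $\mathcal U=\mathcal U_j$. We use case (a) for these two splittings and then, if $N\ge3$, case (b) to pass from $[j+1,j+1,j]$ to $(j+1)I$. Taking $\kappa$ close to $K$ and $\eps$ small, we obtain $F_{j+1}$ and $U_{j+1}\subseteq U_j$ such that $D^2F_{j+1}=(j+1)I$ near $U_{j+1}\times\{0\}$ and
\begin{gather}
\|F_{j+1}-F_j\|_{C^1}+\|\partial_1\partial_2(F_{j+1}-F_j)\|_\infty\le2^{-j},\label{small}\\
|U_{j+1}|\ge(1-j^{-2})\,\gamma_j\,|U_j| .\notag
\end{gather}
Moreover, at each point either $D^2F_{j+1}=D^2F_j$ or $D^2F_{j+1}\in\mathcal U_j$. It follows that, for some $c>0$ and all $i\ge j\ge j_0$,
\begin{equation}\label{stair}
|U_j|\ge c\,j^{-m_K},\qquad D^2F_i\in\mathcal U_{j_0}\ \text{ in }\R^N,\qquad D^2F_i\in\mathcal U_j\ \text{ on }U_j\times\{0\}.
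\end{equation}

\emph{Step 2} (The integrand).
By \eqref{small}, $F_j$ converges in $C^1$ to a convex function $F$. All the $F_j$ coincide with $F_{j_0}$ outside a fixed ball $B$. Hence $F$ is not affine, and
\[
\int_B|D^2F_j|^N\,dz\le C\int_B\det D^2F_j\,dz=C\,j_0^N\,|B| .
\]
So $D^2F_j\rightharpoonup D^2F$ in $L^N_\loc$. The closure of $\mathcal U_{j_0}$ is convex, and therefore it contains $D^2F$ a.e. Thus $F$ is $K$-q.u.c.

\emph{Step 3} (The solution).
For $u=x_1x_2$ we have $Du=(x_2,x_1,0)$. The fields $V_j=DF_j(Du)$ converge uniformly to $V=DF(Du)$, and
\[
\Div V_j=2\,(\partial_1\partial_2F_j)(x_2,x_1,0),\qquad\partial_2V_j^1=(\partial_1^2F_j)(x_2,x_1,0).
\]
By \eqref{small}, $\Div V_j$ converges uniformly to a bounded continuous $f$. Hence $u$ is a weak solution of \eqref{eq}, and $V\in W^{1,2}_\loc$ by Theorem \ref{main}.

By \eqref{stair}, $\partial_2V_i^1\ge j/K$ on the open set $\{x:(x_2,x_1)\in U_j\}$ for all $i\ge j$. This inequality passes to the limit as $i\to\infty$. Consequently
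\[
|\{x\in(0,1)^N:|DV|\ge j/K\}|\ge c\,j^{-m_K}\qquad\text{for all }j\ge j_0 .
\]
For $g\in L^{m_K}$ one has $t^{m_K}|\{|g|\ge t\}|\to0$ as $t\to\infty$. Hence $DV\notin L^{m_K}((0,1)^N)$.
\end{proof}

\section{Applications}\label{appl}

For the $p$-Poisson equation, Theorem \ref{main} replaces the exponent $2+\sigma_0(N,p)$ of \cite{DKM} by an explicit one, independent of the dimension. We do not claim that it is optimal for this particular operator.

\begin{corollary}
Let $p>1$, $p\ne2$, and let $u\in W^{1,p}_\loc(\Omega)$ solve $\Delta_pu=f\in L^m_\loc(\Omega)$. Then $|Du|^{p-2}Du\in W^{1,m}_\loc(\Omega)$, provided that
\[
1<m<\frac{2\max\{p-1,1\}}{|p-2|}.
\]
\end{corollary}

\begin{proof}
The Hessian of $|z|^p/p$ has eigenvalues $|z|^{p-2}$ and $(p-1)|z|^{p-2}$. We apply Theorem \ref{main} with $K=\max\{p-1,1/(p-1)\}$.
\end{proof}

The second consequence concerns the continuity of the gradient. For $N\ge3$, the Cordes condition of \cite{GM} gives it when $K-1$ is of order $N^{-3}$. The condition below allows every $K<3$ when $N=3$, and every $K<2$ when $N=4$.

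\begin{corollary}
Let $F$ be $K$-q.u.c.\ with $(N-2)K<N$, which means that $m_K>N$. If $u$ is a weak solution of \eqref{eq} with $f\in L^m_\loc(\Omega)$ and $N<m<m_K$, then $u\in C^{1,\alpha}_\loc(\Omega)$ with $\alpha=(1-N/m)/K$.
\end{corollary}

\begin{proof}
By Theorem \ref{main} and Morrey's embedding, $V$ is locally H\"older continuous with exponent $1-N/m$. The map $DF^{-1}$ is $K^{N-1}$-quasiconformal, hence locally H\"older continuous with exponent $1/K$. The claim follows from $Du=DF^{-1}(V)$.
\end{proof}

\end{document}
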